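\documentclass[12pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Large fibers of $\phi$, $\sigma$ and their iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study how often Euler's function $\phi$, the sum-of-divisors function $\sigma$ and their iterates can take a single value. For a composition $A=a^{(1)}\circ\cdots\circ a^{(k)}$ with each $a^{(i)}\in\{\phi,\sigma\}$, put
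\[
F_A(x)=\max_{n\le x}\#\{m: A(m)=n\}.
\]
Our main theorem is a lower bound for $F_A(x)$. It proves Pomerance's conjecture on popular values of $\phi$, and Akande's conjecture for the iterates, up to a power of $\log\log\log x$ in the exponent.

We begin with what is known. Write $\log_j$ for the $j$-fold logarithm and, as in \cite{Ak}, let
\[
L_{k,\beta}(x)=\exp\bigl(\log x\,(\log_3x)^\beta/(\log_2x)^k\bigr),\qquad L(x)=L_{1,1}(x).
\]

\begin{known}[Pomerance \cite{Po80,Po89}]
As $x\to\infty$, we have $F_\phi(x)\le x/L(x)^{1+o(1)}$.
\end{known}

\noindent
The same proof applies to $\sigma$. Pomerance conjectured that equality holds, and deduced this from a hypothesis on smooth shifted primes. For a composition of length $k$, Akande \cite{Ak} proved $F_A(x)\le x/L_{k,\beta}(x)^{1+o(1)}$ for each $\beta<k$. For the $k$-th iterate $\phi_k$, the size proposed in \cite{Ak} is
\begin{equation}\label{conj}
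F_{\phi_k}(x)=x\exp\bigl(-(1+o(1))\log x\,\log_{k+2}x/\log_2x\bigr).
\end{equation}

The known lower bounds are much weaker. Erd\H{o}s \cite{Er35} found values $n$ of $\phi$ with more than $n^c$ preimages, and conjectured \cite{Er56} that every $c<1$ is admissible. Baker and Harman \cite{BH} reached $c=0.7039$, and Lichtman \cite{Li} reached $c=0.7156$. Erd\H{o}s' conjecture was recently proved by OpenAI \cite{OA1,OA2}. Those papers treat primes with $p-1$ free of prime factors above $p^{\epsilon}$ for fixed $\epsilon$, and give no rate at which $c$ may approach $1$. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $C_1$ with the following property. Fix a composition $A$ of $k\ge1$ functions from $\{\phi,\sigma\}$. For all large $x$,
\[
F_A(x)\ge x\exp\left(-C_1\frac{\log x\,(\log_3x)^4}{\log_2x}\right).
\]
If $k\ge2$, then $(\log_3x)^4$ may be replaced by $(\log_3x)^2(\log_4x)^4$.
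\end{theorem}

\noindent
Together with Theorem A and an elementary upper bound given in Section \ref{remarks}, this shows that
\begin{equation}\label{order}
\log\frac{x}{F_A(x)}=\frac{\log x}{\log_2x}\,(\log_3x)^{O_A(1)}
\end{equation}
for $A=\sigma$ and for every $A=\phi_k$. Theorem \ref{main} comes from a theorem that finds shifted primes among small multiples of a sparse set.

\begin{theorem}\label{primes}
There is an absolute constant $c_0>0$ with the following property. Let $\eta=\pm1$, let $Z$ be sufficiently large, and let $w$ be an integer with
\begin{equation}\label{range}
\log_2Z\le w\le c_0\sqrt{\log Z}/\log_2Z .
\end{equation}
Let $\cR$ be any set of primes up to $Z^{c_0}$. Let $\cH$ be either the set of integers up to $Z$ composed of primes in $\cR$, or the set of squarefree such integers. If $|\cH|\ge e^{-w}Z$, then there are at least $Z$ primes $gh+\eta$ with $h\in\cH$ and $g$ a positive integer not exceeding $w^{10^4w}$.
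\end{theorem}

\begin{corollary}
There is an absolute constant $C_2$ such that, if $x$ is large, $\eta=\pm1$, and
\[
\exp\bigl(C_2\sqrt{\log x}\,(\log_2x)^2\bigr)\le y=x^{1/u}\le x,
\]
then $p-\eta$ is $y$-smooth for at least $x\exp(-C_2u(\log_2x)^2)$ primes $p\le x$.
\end{corollary}

The main step is a Type II estimate that saves up to $\exp(c\sqrt{\log Z}/\log_2Z)$. The corresponding estimates in \cite{OA2}, and in \cite{HLWW} for other shifts, save fixed powers of $\log Z$. We take four ideas from \cite{OA2}: the use of Cauchy's inequality to reach a determinant equation, the padding of that equation by auxiliary primes, the removal of degenerate lattices, and the treatment of the minor arcs (see also \cite{Two}). The use of high moments of a localized divisibility graph goes back to Helfgott and Radziwi{\l}{\l} \cite{HR} and Pilatte \cite{Pi}.

What is new is the way the divisibility conditions are removed. Our multipliers consist of $w$ small primes and one large prime, and we attach these to different coordinates of the determinant. The resulting graph has an exact translation symmetry that preserves all conditions at the small primes and randomizes those at the large primes. We can therefore use a matrix Chernoff bound in place of an analysis of closed walks, and this lets $w$ grow almost to $\sqrt{\log Z}$. The estimate is proved in Section \ref{bounds}. Theorems \ref{primes} and \ref{main} are deduced in Sections \ref{proof2} and \ref{proof1}.

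Two deep results are used as inputs.

\begin{known}[OpenAI \cite{OA3}]
No Dirichlet $L$-function has a zero with $\Re s>7/8$.
\end{known}

\noindent
Any fixed zero-free half-plane would do, after changing our numerical constants. By Perron's formula (see \cite[Chapter 5]{IK}), Theorem B gives, for $\chi$ modulo $k$, real $t$ and $Y\ge2$,
\begin{gather}
\sum_{p\le Y}\chi(p)p^{it}\ll \frac{1_{\chi=\chi_0}Y}{1+|t|}+Y^{9/10}\log^2\bigl(k(2+|t|)\bigr),\label{psum}\\
\sum_{\substack{m\le Y\\ m\equiv l\ (k)}}\mu(m)\ll kY^{9/10}.\label{musum}
\end{gather}
The second input is a special case of \cite[Theorem 2.2]{DGS}.

\begin{known}[Drappeau, Granville and Shao]
There is a $\delta_1>0$ such that the following holds for large $t$. Take any set of primes up to $t^{\delta_1}$, and let $f$ be the indicator of the integers, or of the squarefree integers, composed of these primes. If $1\le D,|a_1|,|a_2|\le t^{\delta_1}$, then
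\[
\sum_{\substack{r\le t^{0.59}\\ \gcd(r,a_1a_2)=1}}\Biggl|\sum_{h\le t}f(h)\Biggl(1_{a_2h\equiv a_1\,(r)}-\frac1{\phi(r)}\sum_{\substack{\chi\bmod r\\ \operatorname{cond}\chi\le D}}\chi(\overline{a_1}a_2h)\Biggr)\Biggr|\ll\frac{t(\log t)^{10}}{\sqrt D}.
\]
\end{known}

\noindent
\textbf{Notation and conventions.} The letters $p$ and $q$ denote primes, $\tau$ is the divisor function, and $\e(\theta)=e^{2\pi i\theta}$. An integer is $y$-smooth if it has no prime factor above $y$, and $\Psi(x,y)$ counts such integers up to $x$. Norms of matrices are operator norms on $\ell^2$. Schur's test is the fact that $\|T\|^2$ is at most the largest absolute row sum times the largest absolute column sum. In Sections \ref{bounds} and \ref{proof2} all implied constants are absolute, and $k$ is a free variable.

\section{Bounds on some bilinear forms}\label{bounds}

Let $Z$ be large, let $w$ satisfy \eqref{range}, and put $z=w^4$. Go through the primes above $z$ in increasing order and form consecutive blocks $\cP_1,\dots,\cP_w$, closing each block as soon as its sum of reciprocals reaches $1/(2w)$. By Mertens' theorem the blocks lie in $(z,z^2]$. Let $\cC$ be the set of products of one prime from each block, and let $B=\max\cC$. Then
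\begin{equation}\label{sizes}
w^{4w}\le B\le w^{8w},\qquad \min\cC\ge\frac Bz,\qquad |\cP_i|\ge\frac{w^3}2,\qquad \frac{B}{z(2w)^w}\le|\cC|\le\frac B{w^w}.
\end{equation}
Set
\[
Q=B^{1000},\qquad R=B^9,\qquad H=Q/R^2,\qquad X=5BQZ.
\]
Note that $Q=X^{o(1)}$ and $\log X\ll e^w=B^{o(1)}$. Let $\cQ$ be the set of primes in $(Q,2Q]$, and let $\cB=\{cq:c\in\cC,\ q\in\cQ\}$. This section proves the following estimate.

\begin{proposition}\label{typeII}
Suppose that $c_0$ is small enough, $M\ge X^{1/100}$ and $MX^{1/10}\le N\le X/M$. Let $\alpha$ be the restriction of $\mu$ to $(M,2M]$, let $\beta_n\in[-1,1]$ be supported on $(N,2N]$, and let $G=\alpha*\beta$. Then
\[
\sum_{h\ge1}\Bigl(\sum_{b\in\cB}G(bh+\eta)\Bigr)^2\ll e^{-20w}|\cB|^2Z.
\]
\end{proposition}

We start with a lemma on random submatrices. It is a block version of a known argument; compare \cite{RV,CD}.

\begin{lemma}\label{sample}
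Let $T$ be a real symmetric $n\times n$ matrix. Its indices are partitioned into cells, possibly empty, labelled by pairs $(q,\varrho)$ with $q\in\cQ$ and $\varrho\in\mathbb Z/q\mathbb Z$. Suppose that $T$ vanishes between indices with the same $q$, and that
\[
\|T\|\le\Theta Q,\qquad\|\Pi T\|\le\Theta\sqrt Q,\qquad\|\Pi T\Pi'\|\le\Theta
\]
for all coordinate projections $\Pi,\Pi'$ onto cells. Choose one $\varrho$ for each $q$, uniformly and independently, and let $P$ project onto the union of the chosen cells. Then for $u,\nu\ge1$,
\[
\mathbb E\|PTP\|^{2\nu}\le(36u\Theta)^{2\nu}+3n^2e^{-u}(4\Theta Q)^{2\nu}.
\]
\end{lemma}

\begin{proof}
For $\cS\subset\cQ$, let $T^{\cS}$ keep the entries whose row has $q\in\cS$ and whose column has $q\notin\cS$. Averaging over all $\cS$ gives
\begin{equation}\label{decouple}
T=4\,\mathbb E_{\cS}\,T^{\cS}.
\end{equation}
By convexity it suffices to bound the moment of $4\|P'TP''\|$ for fixed $\cS$. Here $P'$ and $P''$ are the parts of $P$ belonging to $\cS$ and to its complement, so they are independent.

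The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} concerns independent positive semidefinite $n\times n$ matrices $Y_i$ of norm at most $\lambda$. With $\mu_0=\|\sum\mathbb EY_i\|$, it gives $\mathbb P(\|\sum Y_i\|\ge t)\le n(e\mu_0/t)^{t/\lambda}$ for $t>\mu_0$. For a fixed matrix $Y$, apply this to $Y^{\mathsf T}P'Y$, which is a sum of one independent term for each $q\in\cS$. Outside an event of probability at most $ne^{-u}$,
\[
\|P'Y\|^2\le8\|Y\|^2/Q+u\max_\Pi\|\Pi Y\|^2.
\]
The same holds for $P''$. Use it for $P''$ with $Y=T$, and with $Y=T\Pi$ for each nonempty cell. This gives $\|TP''\|^2\le9u\Theta^2Q$ and $\|\Pi TP''\|^2\le9u\Theta^2$. Now condition on $P''$ and use it for $P'$ with $Y=TP''$. We obtain $\|P'TP''\|\le9u\Theta$ outside an event of probability at most $3n^2e^{-u}$. On that event we use $\|T\|\le\Theta Q$.
\end{proof}

Next we introduce the sums obtained by opening the square in Proposition \ref{typeII}. For $c,c'\in\cC$, $q,q'\in\cQ$ and $r\in\mathbb Z$, let $S(r)$ be the sum of $\alpha_m\beta_n\alpha_{m'}\beta_{n'}$ over the solutions of
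\begin{equation}\label{eqn}
cq'(mn'-\eta)-c'q(m'n-\eta)=r,\qquad c'\mid mn'-\eta,\qquad c\mid m'n-\eta,
\end{equation}
with $m,m'\in(M,2M]$ and $n,n'\in(N,2N]$. If $q\ne q'$, then
\begin{equation}\label{S0}
S(0)=\sum_{h\ge1}G(c'qh+\eta)G(cq'h+\eta).
\end{equation}
For trivial bounds we use Cauchy's inequality and Shiu's estimate \cite{Sh}
\begin{equation}\label{shiu}
\sum_{\substack{u\le4X\\u\equiv l\ (k)}}\tau(u)^2\ll\frac{X(\log X)^3}{k}\qquad(k\le X^{1/2},\ \gcd(l,k)=1).
\end{equation}
For prime $k$ this also holds when $l=0$.

Fix a smooth even function $W\ge0$ supported in $[-1,1]$ with $\int W=1$. We shall compare the indicator $\delta(r)$ of $r=0$ with the even function
\[
K(r)=\frac1HW\Bigl(\frac rH\Bigr)\sum_{k\le R}\ \sum_{\substack{l\bmod k\\\gcd(l,k)=1}}\e\Bigl(\frac{lr}k\Bigr).
\]
It satisfies $K(r)\ll R^4/Q$ and $\sum_r|K(r)|\ll R^2$. The next lemma follows the approach of Matom\"aki and Radziwi{\l}{\l} \cite{MR}, which Theorem B makes very short.

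\begin{lemma}\label{major}
For all $c,c'\in\cC$ we have $\sum_{q\ne q'}\sum_rK(r)S(r)\ll XQ/R$.
\end{lemma}

\begin{proof}
When $q=q'$ only $r=0$ contributes, because $q\mid r$. These terms total $O(R^4X(\log X)^3)$, so we may include them. Write $mn'=u+\eta$ and $m'n=u'+\eta$. Fix a fraction $l/k$ in $K$, the class of $u$ modulo $kc'$, and the class of $u'$ modulo $kc$. This leaves at most $R^4$ sums of the form
\[
\Sigma=\frac1H\sum_{q,q',u,u'}\e\Bigl(\frac{l_1q'}k\Bigr)\gamma_1(u)\,\e\Bigl(\frac{l_2q}k\Bigr)\gamma_2(u')\,W\Bigl(\frac{cq'u-c'qu'}H\Bigr),
\]
where $\gamma_i(u)$ is $G(u+\eta)$ restricted to a progression of modulus at most $BR$.

Put $Y=cQMN$ and $T_0=Y/H=cR^2MN$. Let $\lambda_1=\log(cq'u/Y)$ and $\lambda_2=\log(c'qu'/(cq'u))$. The last factor in $\Sigma$ is $W(T_0e^{\lambda_1}(1-e^{\lambda_2}))$. Since $\lambda_1\ll1$, we may multiply it by a fixed smooth cutoff in $\lambda_1$. Its Fourier transform is then $\ll T_0^{-1}(1+|t_1|)^{-10}(1+|t_2|/T_0)^{-10}$. Fourier inversion and Cauchy's inequality give
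\[
\Sigma\ll\frac1Y\max_{i=1,2}\int_{\mathbb R}\frac{|E_i(t)\Gamma_i(t)|^2}{(1+|t|/T_0)^5}\,dt,
\]
where $E_i(t)=\sum_{q\in\cQ}\e(l_iq/k)q^{it}$ and $\Gamma_i(t)=\sum_u\gamma_i(u)u^{it}$.

For $|t|\le Q$, partial summation and \eqref{musum} give $\Gamma_i(t)\ll Q(BR)^2NM^{9/10}\ll MN/Q^2$. This range contributes $O(X)$. In the other ranges we use the mean value theorem,
\[
\int_{-T_1}^{T_1}|\Gamma_i(t)|^2dt\ll T_1MN(\log X)^3\qquad(T_1\ge T_0).
\]
For $Q<|t|\le X^2$, expanding in characters modulo $k$ and using \eqref{psum} gives $E_i(t)\ll RQ^{9/10}(\log X)^2$. This range contributes $O(R^4Q^{4/5}X(\log X)^7)$. The range $|t|>X^2$ contributes $O(1)$, by the trivial bound for $E_i$. The lemma follows because $R^9(\log X)^7\ll Q^{1/5}$.
\end{proof}

Call a pair of integers $(m,s)$ with $M<m\le2M$ \emph{good} if
\begin{equation}\label{good}
ks\equiv l\pmod m,\qquad|k|\le MQ^{-3/5},\qquad|l|\le Q^{2/5}
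\end{equation}
has no solution other than $k=l=0$, and \emph{bad} otherwise. This depends only on $m$ and $s\bmod m$. Define $S^*(r)$ like $S(r)$, with the further conditions that $q\nmid m$, that $q'\nmid m'$, and that $(m,qn)$ and $(m',q'n')$ are good.

\begin{lemma}\label{bad}
If $q\ne q'$, then $\sum_r|\delta(r)-K(r)|\,|S(r)-S^*(r)|\ll X/(QR)$.
\end{lemma}

\begin{proof}
The equation in \eqref{eqn} reads $cq'mn'-c'qm'n=\Delta$, where $\Delta=r+\eta(cq'-c'q)$. At most two integers $r$ with $|r|\le H$ have $\gcd(\Delta,qq')>1$, and $r=0$ is not one of them. For any $r$, the products $mn'$ and $m'n$ determine each other, and they lie in fixed classes modulo $q$ and $q'$ respectively. By \eqref{shiu}, the two exceptional values contribute $O(R^4XQ^{-2}(\log X)^3)$, which is acceptable.

For the other $r$ we have $\Delta\ne0$, and automatically $q\nmid m$ and $q'\nmid m'$. By symmetry it is enough to show that $O(XQ^{-21/20})$ solutions have $(m,qn)$ bad.

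For given $m$ and $k\ge1$, at most $2Q^{2/5}+\gcd(k,m)$ classes $s$ satisfy \eqref{good} for some $l$. Summing over $k$ and $m$, we find that there are $O(M^2Q^{-1/5})$ bad pairs $(m,s\bmod m)$. Fix one, and require $qn\equiv s\pmod m$. Then $g=\gcd(m,s)$ divides $\Delta$. The congruence $c'm's\equiv-\Delta\pmod m$ leaves at most $Bg$ values of $m'$. For each of these, $n$ lies in one class modulo $mq'$, and then $n'$ is determined. So the pair accounts for $O(BgN/(MQ))$ solutions.

There are $O(M^2/g^2)$ pairs $(m,s\bmod m)$ with a given $g$. By Cauchy's inequality the total is
\[
\ll\frac{BN}{MQ}\bigl(M^2Q^{-1/5}\bigr)^{1/2}\bigl(M^2\tau(|\Delta|)\bigr)^{1/2}\ll XQ^{-21/20},
\]
since $|\Delta|\le3BQ$.
\end{proof}

We now write these sums as a quadratic form. Put
\[
g_0=e^{120w},\qquad C=3^{200},\qquad J=Cw,\qquad D=B^J.
\]
Let $\cD\subset[1,D]$ be the set of products of $J$ distinct primes from each $\cP_i$. Given $c,c'\in\cC$, the number of pairs $d,d'\in\cD$ with $d/c=d'/c'\in\mathbb Z$ is $\prod_i\binom{|\cP_i|-\epsilon_i}{J-1}$, where $\epsilon_i\in\{1,2\}$ counts the primes of $\cP_i$ dividing $cc'$. Since $\sum_iJ/|\cP_i|=o(1)$, this number equals
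\begin{equation}\label{kappa}
\frac{|\cD|J^w}{\kappa(c,c')|\cC|},\qquad\text{where }1\le\kappa(c,c')=\kappa(c',c)\le2.
\end{equation}

A \emph{vertex} is a tuple $v=(d,m,s,q)$ with $d\in\cD$, $(m,s)$ good, $q\in\cQ$ and $q\nmid m$. We do not require $q\mid s$. The \emph{position} of $v$ is $\xi(v)=s/(dm)$, and its \emph{cell} is $(q,\xi(v)\bmod q)$. For $f\in\{\delta,K\}$, put $T_f(v,v')=0$ if $q=q'$, and otherwise
\[
T_f(v,v')=\sum_{c,c'}\kappa(c,c')\,f\bigl(c(ms'-\eta q')-c'(m's-\eta q)\bigr).
\]
The sum is over $c,c'\in\cC$ with
\begin{equation}\label{edge}
\gcd(c,c')\le g_0,\qquad d/c=d'/c'\in\mathbb Z,\qquad c'\mid ms'-\eta q',\qquad c\mid m's-\eta q.
\end{equation}
Both matrices are symmetric, and every nonzero term has
\begin{equation}\label{local}
|cms'-c'm's|\le3BQ.
\end{equation}
Both matrices are also invariant under the permutation
\begin{equation}\label{shift}
(d,m,s,q)\longmapsto(d,m,s+dm,q)
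\end{equation}
of the vertices, because $cd'=c'd$, $c\mid d$ and $c'\mid d'$. This permutation adds $1$ to the position.

Let $T=T_\delta-T_K$. Put $\Phi(v)=\alpha_m\beta_{s/q}$ if $q\mid s$, and $\Phi(v)=0$ otherwise. By \eqref{kappa},
\begin{equation}\label{form}
\langle\Phi,T\Phi\rangle=\frac{|\cD|J^w}{|\cC|}\sum_{\gcd(c,c')\le g_0}\ \sum_{q\ne q'}\ \sum_r\bigl(\delta(r)-K(r)\bigr)S^*(r).
\end{equation}
The next two lemmas verify the hypotheses of Lemma \ref{sample}. By a \emph{cell sum} we mean the sum of the absolute values of the entries in one row over the columns in one cell.

\begin{lemma}\label{sparse}
The row sums of $T_\delta$ are $O(zC^wQ)$, and its cell sums are at most $2g_0$.
\end{lemma}

\begin{proof}
Fix $v=(d,m,s,q)$. A term in its row is a solution of
\begin{equation}\label{zero}
cms'=c'(m's-\eta q)+\eta cq'.
\end{equation}
First fix $c$ and $c'$. The last condition in \eqref{edge} forces $\gcd(s,c)=1$ and determines $m'$ modulo $c$. If two solutions differ by $ck$ in $m'$ and by $l$ in $q'$, then $c'ks+\eta l\equiv0\pmod m$. So $(k,l)$ lies in a lattice of covolume $m$, and in the box $|k|\le M/c$, $|l|\le Q$. As $(m,s)$ is good, the first minimum of this box is at least $1/(BQ^{3/5})$. By Minkowski's second theorem the box contains $O(BQ^{3/5}+Q/c)=O(zQ/B)$ lattice points. There are $J^w$ choices of $c\mid d$ and at most $B/w^w$ choices of $c'$. This proves the first claim.

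Now take two terms, indexed by $i=1,2$, whose columns $v_i'$ lie in the same cell. Dividing \eqref{zero} by $c_id_i'm_i'=c_i'dm_i'$ gives
\[
m\,\xi(v_i')\equiv(s-\eta q/m_i')/d\pmod{q'}.
\]
Since $q\ne q'$, it follows that $m_1'\equiv m_2'\pmod{q'}$. The congruence $\xi(v_1')\equiv\xi(v_2')$ then gives $q'\mid c_1c_2's_1'-c_2c_1's_2'$. Eliminating $q$ between the two equations \eqref{zero}, we get
\[
m(c_1c_2's_1'-c_2c_1's_2')=c_1'c_2'(m_1'-m_2')s+\eta q'(c_1c_2'-c_2c_1').
\]
After division by $q'$, this says that $ks\equiv l\pmod m$ with
\[
k=c_1'c_2'(m_1'-m_2')/q',\qquad l=\eta(c_2c_1'-c_1c_2').
\]
Here $|k|\le B^2M/Q$ and $|l|\le B^2$, so goodness forces $k=l=0$. Thus $c_1/c_1'=c_2/c_2'$ and $m_1'=m_2'$, whence $v_1'=v_2'$. At most $g_0$ pairs $c,c'$ allowed by \eqref{edge} have a given ratio, and each has weight at most $2$.
\end{proof}

\begin{lemma}\label{minor}
The absolute row sums of $T_K$ are $O(B^{42}Q)$, and its cell sums are $O(B^{41}Q^{-2/5})$. Moreover $\|T\|\ll Q$.
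\end{lemma}

\begin{proof}
For good $(m_0,s_0)$ and $c\in\cC$, consider the parallelogram
\[
\Omega=\{(x,y):|x|\le2BM,\ |cm_0y-s_0x|\le24B^3Q\}.
\]
It contains every point $(c'm',s')$ whose slope $s'/(c'm')$ is within $6BQ/M^2$ of $s_0/(cm_0)$. Its area is $O(B^4Q)$, and by goodness its first minimum is $\gg B^{-3}Q^{-3/5}$. In a reduced basis of $\mathbb Z^2$, its integer points therefore lie in a box
\begin{equation}\label{box}
|x_1|\le L_1,\quad|x_2|\le L_2,\qquad1\le L_2\le L_1\ll B^3Q^{3/5},\qquad L_1L_2\ll B^4Q.
\end{equation}
Fix a row $v$, and fix $c,c',q'$. By \eqref{local} and \eqref{box} there are $O(B^4Q)$ possible points $(c'm',s')$. Prescribing the cell imposes a nontrivial linear congruence modulo $q'$, which leaves $O(L_1)$ of them. As $K\ll R^4/Q$, the first two claims follow.

To bound $\|T\|$, we use \eqref{decouple} to remove the condition $q\ne q'$. Then we fix $c$, $c'$, $m\bmod c'$ and $m'\bmod c$, in at most $B^4$ ways. The last two conditions in \eqref{edge} now restrict rows and columns separately, and the matrix is a direct sum over $d/c=d'/c'$. Group the rows and columns by their slopes $s/(cm)$ and $s'/(c'm')$, in intervals of length $3BQ/M^2$. By \eqref{local} each summand is block tridiagonal. It is thus enough to bound by $O(B^4Q/R)$ the norm of the matrix
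\[
\Bigl((\delta-K)\bigl(\det(\mathbf x,\mathbf y)-\eta cq'+\eta c'q\bigr)\Bigr)_{(\mathbf x,q),\,(\mathbf y,q')},
\]
where $\mathbf x$ and $\mathbf y$ run over a box \eqref{box}, taken in a basis of determinant $1$.

Write $(\delta-K)(r)=\int_0^1(1-\widehat K(\theta))\e(\theta r)\,d\theta$. Test the matrix against two vectors, and sum over $q$ and $q'$ inside the integral. Cauchy's inequality and Parseval's identity in these two variables bound the norm by
\[
\sup_\theta|1-\widehat K(\theta)|\,\|E_\theta\|,\qquad E_\theta=\bigl(\e(\theta(x_1y_2-x_2y_1))\bigr)_{\mathbf x,\mathbf y}.
\]
By Poisson summation, $\widehat K(\theta)=\sum\widehat W(H(\theta-l/k))$, summed over all rationals of denominator at most $R$. These are $R^{-2}$-separated. Hence $\widehat K\ll1$ everywhere, and $\widehat K(\theta)=1+O(1/R)$ within $R/Q$ of any of them.

Choose a reduced fraction with $k\le Q/R$ and $|\theta-l/k|\le R/(kQ)$. If $k\le R$, the trivial bound $\|E_\theta\|\ll L_1L_2$ suffices. Suppose $k>R$. The matrix $E_\theta$ is, up to the order of its columns, the tensor product of $E=(\e(\theta xy))_{|x|\le L_1,|y|\le L_2}$ with $E^*$. Therefore
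\[
\|E_\theta\|=\|EE^*\|\ll\sum_{|x|\le2L_1}\min\Bigl(L_2,\frac1{|\sin\pi\theta x|}\Bigr)\ll\Bigl(\frac{L_1}k+1\Bigr)(L_2+k\log2k)\ll\frac{B^4Q}R.\qedhere
\]
\end{proof}

The vector $\Phi$ lives on one cell for each $q$. The symmetry \eqref{shift} lets us treat these cells as random.

\begin{lemma}\label{quad}
If $c_0$ is small enough, then $\langle\Phi,T\Phi\rangle\ll e^{64w}C^{w/2}|\cD|XQ$.
\end{lemma}

\begin{proof}
Apply Schur's test to $T_\delta$ and $T_K$ separately. By Lemmas \ref{sparse} and \ref{minor}, every finite principal submatrix of $T$ satisfies the hypotheses of Lemma \ref{sample} with $\Theta=e^{61w}C^{w/2}$. Also, the absolute row sums of $T$ are at most $Q^2$.

Choose $\lambda\in[3BQ/M^2,\,Q^2/M^2]$ with $1/\lambda\in\mathbb Z$. Call the intervals $[i\lambda,(i+2)\lambda)$, $i\in\mathbb Z$, \emph{windows}. A window contains the positions of at most $D^3$ vertices. Indeed, for each $d$ and $q$ there are $O(DQ^2)$ possible values of $s/m$, as these are $1/(4M^2)$-separated. Each value comes from at most $Q$ good pairs, because goodness implies $\gcd(m,s)\le2Q^{3/5}$.

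By \eqref{local}, $T(v,v')=0$ unless $|\xi(v)-\xi(v')|\le\lambda$. Let $\rho(I)$ be the norm of $T$ restricted to the vertices with $\xi(v)\in I$ and $q\mid s$. Let $\Phi_I$ be the restriction of $\Phi$ to these vertices. Summing over windows, we have
\begin{equation}\label{windows}
|\langle\Phi,T\Phi\rangle|\le2\sum_I\rho(I)\|\Phi_I\|^2.
\end{equation}
On the support of $\Phi$ we have $0<\xi\le4NQ/M$. Put $L_0=\lceil4NQ/M\rceil+1$. We need only the windows $I+j$, where $I$ is one of the $1/\lambda$ windows with $-1\le i<1/\lambda-1$, and $0\le j<L_0$. Their number is $O(X)$.

Fix such an $I$, and let $T_I$ be $T$ restricted to all vertices with position in $I$. By the symmetry \eqref{shift}, $\rho(I+j)=\|P_jT_IP_j\|$, where $P_j$ projects onto the cells $(q,-j)$, $q\in\cQ$. Take $\nu=\lceil4(\log D)/w\rceil$ and expand $\operatorname{tr}(P_jT_IP_j)^{2\nu}$. Each term imposes congruences on $j$ modulo some primes of $\cQ$. By the Chinese remainder theorem, the proportion of $j$ satisfying them differs by $O(1/L_0)$ from the corresponding probability for the random projection $P$ of Lemma \ref{sample}. Hence
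\[
\frac1{L_0}\sum_j\rho(I+j)^{2\nu}\le D^3\,\mathbb E\|PT_IP\|^{2\nu}+O\Bigl(\frac{D^3Q^{4\nu}}{L_0}\Bigr).
\]
By \eqref{sizes}, $\log D\ll w^2\log w$ and $\nu\log Q\ll(w\log w)^2$. So \eqref{range} gives, for small $c_0$,
\begin{equation}\label{room}
D^6Q^{4\nu}\le X^{1/10}\le L_0.
\end{equation}
Put $\Theta_1=e^{3w}\Theta$. Lemma \ref{sample} with $u=e^w$ gives $\mathbb E\|PT_IP\|^{2\nu}\ll(e^{-w}\Theta_1)^{2\nu}\le D^{-8}\Theta_1^{2\nu}$. The average of $(\rho(I+j)/\Theta_1)^{2\nu}$ over $j$ is therefore $O(D^{-3})$.

Finally, insert $\rho\le\Theta_1+\Theta_1(\rho/\Theta_1)^{2\nu}$ in \eqref{windows}, and use $\|\Phi_I\|^2\le D^3$ for the second term. The result is $O(\Theta_1(\|\Phi\|^2+X))$, and $\|\Phi\|^2\ll|\cD|XQ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII}]
Open the square, writing the two elements of $\cB$ as $c'q$ and $cq'$. By \eqref{shiu}, each pair contributes $O(zZ(\log X)^3)=O(e^{4w}Z)$. If $\gcd(c,c')>g_0$, then $c$ and $c'$ share at least $j=\lceil\log g_0/(8\log w)\rceil$ primes. The proportion of such pairs is at most
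\[
\Bigl(\sum_i|\cP_i|^{-1}\Bigr)^j\le(2/w^2)^j\le g_0^{-1/5}=e^{-24w}.
\]
We may discard them, and also the proportion $1/|\cQ|$ of pairs with $q=q'$.

By \eqref{S0}, each remaining pair contributes
\[
S(0)=\sum_rK(r)S(r)+\sum_r(\delta-K)(r)\,(S-S^*)(r)+\sum_r(\delta-K)(r)\,S^*(r).
\]
By Lemmas \ref{major} and \ref{bad}, the first two sums contribute $O(B^2XQ/R)=O(Q^2Z/B^6)$ in total, which is acceptable. By \eqref{form} and Lemma \ref{quad}, the third contributes
\[
\ll e^{64w}C^{-w/2}\,|\cC|XQw^{-w}\ll e^{68w}C^{-w/2}|\cB|^2Z.
\]
In the last step we used \eqref{sizes} and $|\cQ|\gg Q/\log X$. Since $C>e^{200}$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{primes}}\label{proof2}

We keep the notation of Section \ref{bounds}, and assume also that $c_0\le\delta_1/2$. We shall prove
\begin{equation}\label{goal}
\sum_{b\in\cB}\sum_{h\in\cH}\Lambda(2bh+\eta)\ge(1+o(1))|\cB||\cH|.
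\end{equation}
This is enough. The numbers $2bh+\eta$ are at most $X$, and each arises from at most $|\cC|\log X$ pairs $b,h$. Proper prime powers are thus negligible, and \eqref{goal} produces $\gg|\cQ|e^{-w}Z/(\log X)^2$ primes. This exceeds $Z$. Also $2b\le4B^{1001}\le w^{10^4w}$.

Let $U=X^{1/100}$ and $V=X^{11/20}$. Vaughan's identity gives
\[
\Lambda\ge\mu_{\le U}*\log{}-\mu_{\le U}*\Lambda_{\le V}*1+\mu_{>U}*(\Lambda_{>V}*1).
\]
We have $0\le\Lambda_{>V}*1\le\log$. So on $[1,X]$ the last term is a sum of $O((\log X)^2)$ functions $G$ as in Proposition \ref{typeII}, each multiplied by $\log X$. By Cauchy's inequality, it contributes $O(e^{-10w}|\cB|Z(\log X)^3)=o(|\cB||\cH|)$ to \eqref{goal}.

For the other two terms we claim that, for all $t\le Z$,
\begin{equation}\label{typeI}
\sum_{r\le UV}\Biggl|\sum_{b\in\cB}\sum_{\substack{h\in\cH\\h\le t}}\Bigl(1_{r\mid2bh+\eta}-\frac{1_{\gcd(r,2bh)=1}}{\phi(r)}\Bigr)\Biggr|\ll\frac{|\cB|Z}{B^{1/3}}.
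\end{equation}
For $t\le Z^{0.99}$ this follows from the divisor bound. For larger $t$ we have $UV\le t^{0.59}$, and we apply Theorem C for each $b$, with $a_1=-\eta$, $a_2=2b$ and conductor bound $B$. The error is acceptable. For each $r$ there remain at most $B^2$ nonprincipal characters, each with weight $1/\phi(r)$. By \eqref{psum} they satisfy $\sum_b\chi(b)\ll|\cC|Q^{9/10}(\log X)^2$, and \eqref{typeI} follows.

Write $\log(2bh+\eta)=\log(2bZ)-\int_h^Zdt/t+O(1/h)$ and apply \eqref{typeI}. Up to $o(|\cB||\cH|)$, the first two terms contribute $\sum_{b,h}\mathcal M(2bh)$, where
\[
\mathcal M(n)=\sum_{\substack{d\le U\\\gcd(d,n)=1}}\frac{\mu(d)}{\phi(d)}\log\frac nd-\sum_{\substack{d\le U,\ l\le V\\\gcd(dl,n)=1}}\frac{\mu(d)\Lambda(l)}{\phi(dl)}.
\]
To evaluate this, note that
\[
\sum_{\gcd(d,n)=1}\frac{\mu(d)}{\phi(d)d^s}=\frac{E_n(s)}{\zeta(1+s)},\qquad E_n(0)=\frac n{\phi(n)}\prod_{p\nmid n}\Bigl(1-\frac1{(p-1)^2}\Bigr).
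\]
For $n\le X^2$ the Euler product $E_n(s)$ is holomorphic and $O(X^{o(1)})$ in $\Re s\ge-1/8$. Theorem B and Perron's formula give, for $Y>0$,
\[
\Sigma_n(Y):=\sum_{\substack{d\le Y\\\gcd(d,n)=1}}\frac{\mu(d)}{\phi(d)}\ll\frac{X^{o(1)}}{Y^{1/10}},\qquad-\sum_{\substack{d\le U\\\gcd(d,n)=1}}\frac{\mu(d)\log d}{\phi(d)}=E_n(0)+o(1).
\]
If $l$ is a power of a prime $p\nmid n$, then
\[
\sum_{\substack{d\le U\\\gcd(d,n)=1}}\frac{\mu(d)}{\phi(dl)}=\frac{\Sigma_{np}(U)}{\phi(l)}-\frac{\Sigma_{np}(U/p)}{\phi(pl)}\ll\frac{X^{o(1)}}{lU^{1/10}}.
\]
Hence $\mathcal M(n)=E_n(0)+o(1)$ uniformly for $n\le X$. For even $n$ we have $E_n(0)\ge2\prod_{p>2}(1-(p-1)^{-2})>1$. This proves \eqref{goal}, and with it Theorem \ref{primes}.\qed

\medskip
For the applications we need the following consequence of \cite{CEP}. There is a constant $u_0$ such that
\begin{equation}\label{smooth}
\Psi(Z,Z^{1/u})\ge Zu^{-2u}\qquad(u_0\le u\le\sqrt{\log Z}).
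\end{equation}

\begin{proof}[Proof of the Corollary]
By decreasing $y$ and increasing $C_2$, we may assume that $u$ exceeds a large constant. Take $w=\lceil2u\log_2x\rceil$ and $Z=x/(2w^{10^4w})$. If $C_2$ is large, then $Z\ge\sqrt x$, condition \eqref{range} holds, and $w^{10^4w}\le y\le Z^{c_0}$. By \eqref{smooth}, Theorem \ref{primes} applies to the set of $y$-smooth numbers up to $Z$. It gives at least $Z$ primes of the required kind.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

We use the method of Erd\H{o}s \cite{Er35} and Pomerance \cite{Po80}, which is to form many products of primes on which $A$ takes few values. Put $y=\log x$, $\ell=\log_2x$ and $v=\log_3x$. Let $c_1>0$ be a small absolute constant, and define $\eta$ by $a^{(k)}(p)=p-\eta$. Counting the possible exponent vectors gives
\begin{equation}\label{few}
\Psi(x,y)\le\binom{\pi(y)+\lfloor2y\rfloor}{\pi(y)}=\exp\bigl(O(yv/\ell)\bigr).
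\end{equation}

\noindent\emph{The first bound.} Take
\[
u=c_1\ell/v^4,\qquad Z=y^u,\qquad w=\lceil2uv\rceil.
\]
Then $w\log_2Z\ll uv^2=\sqrt{c_1\log Z}$, so \eqref{range} holds. Also $w\log w=o(\ell)$, so $2w^{10^4w}\le y$. By \eqref{smooth} and Theorem \ref{primes}, there are at least $Z$ primes $p\le Zy$ for which $p-\eta$ is $y$-smooth. Let
\begin{equation}\label{r}
r=\lfloor\log(x/y^k)/\log(Zy)\rfloor.
\end{equation}
The number of products $m$ of $r$ distinct such primes is at least
\begin{equation}\label{many}
(Z/y)^r\ge\frac{x}{Zy^{k+1+2r}}\ge x\exp\bigl(-O(y/u)\bigr).
\end{equation}
Each $m$ is at most $x/y^k$. Since $\sigma(n)\le yn$ for $n\le x$, the value $A(m)$ and all the intermediate values are at most $x$. The integer $a^{(k)}(m)$ is $y$-smooth and determines $A(m)$. Dividing \eqref{many} by \eqref{few} gives $F_A(x)\ge x\exp(-O(y/u))$, which is the first bound.

\medskip\noindent\emph{The second bound.} Let $k\ge2$, and define $\eta'$ by $a^{(k-1)}(p)=p-\eta'$. We apply Theorem \ref{primes} twice. First apply it, with shift $\eta'$ and parameter $\lceil2v\log v\rceil$, to the $y$-smooth numbers up to $Z_1=y^v$. This gives at least $Z_1$ primes $p$ with $p-\eta'$ being $y$-smooth and
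\[
p\le X_1,\qquad\text{where } Z_1\le X_1\le Z_1\exp\bigl(O(v(\log v)^2)\bigr).
\]
Let $\cR_0$ consist of those that exceed $y$. Now put
\[
\nu=\Bigl\lfloor\frac{c_1\ell}{v^3(\log v)^4}\Bigr\rfloor,\qquad u=\nu v,\qquad Z=X_1^\nu,
\]
so that $u\ell\le\log Z\le2u\ell$. Suppose that $\cR$ is obtained by deleting at most $y$ primes from $\cR_0$. The number of products of $\nu$ distinct primes of $\cR$ is at least
\[
\bigl(Z_1/(2\nu)\bigr)^\nu\ge e^{-w}Z,\qquad w=\lceil C_3u(\log v)^2\rceil,
\]
where $C_3$ is absolute and independent of $c_1$. We have $w\log_2Z\ll uv(\log v)^2\le\sqrt{c_1\log Z}$. So \eqref{range} holds, and again $2w^{10^4w}\le y$. Also $X_1\le Z^{c_0}$. Theorem \ref{primes} therefore gives at least $Z$ primes $gh+\eta\le Zy$ with $g\le y$ and with $h$ a squarefree product of primes in $\cR$.

Define $r$ by \eqref{r} with the present $Z$, and choose distinct primes $p_i=g_ih_i+\eta$ for $i=1,\dots,r$ in turn. At step $i$, delete from $\cR_0$ the prime factors of $h_1\cdots h_{i-1}$. There are at most $y$ of them, so every step offers at least $Z/2$ choices. We obtain at least $(Z/2)^r/r!\ge(Z/y)^r$ products $m=p_1\cdots p_r\le x/y^k$, and \eqref{many} applies.

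For each of these, $a^{(k)}(m)=gh$ with $g=\prod g_i$ and $h=\prod h_i$. Here $g$ is $y$-smooth, and $h$ is a squarefree product of primes in $\cR_0$, so the two are coprime. Hence
\[
a^{(k-1)}\bigl(a^{(k)}(m)\bigr)=a^{(k-1)}(g)\prod_{p\mid h}(p-\eta').
\]
The last product is $y$-smooth. Thus $A(m)$ is determined by two $y$-smooth integers up to $x$. Dividing by $\Psi(x,y)^2$ gives $F_A(x)\ge x\exp(-O(y/u))$. Since $1/u\ll v^2(\log v)^4/\ell$, this completes the proof of Theorem \ref{main}.\qed

\section{Remarks}\label{remarks}

For $k\ge2$, the estimate \eqref{order} needs an upper bound with only one power of $\log_2x$ in the denominator. Rankin's method supplies one. We have not tried to optimize it.

\begin{proposition}
For fixed $k$, we have $F_{\phi_k}(x)\le x/L_{1,-k}(x)^{1+o(1)}$.
\end{proposition}

\begin{proof}
Keep $\ell=\log_2x$ and $v=\log_3x$, and let $n\le x$. Let $\cR_0$ be the set of prime factors of $n$, and let $\cR_{j+1}$ be the set of $p$ for which $p-1$ is composed of primes in $\cR_j$. Any $m$ with $\phi_k(m)=n$ is composed of primes in $\cR_k$, and is at most $x\log x$. Put $\epsilon_j=1/(\ell v^j)$. We claim that
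\[
S_j:=\sum_{p\in\cR_j}p^{\epsilon_j-1}\ll_jv.
\]
For $j=0$, split the sum at $p=\log x$ and use $|\cR_0|\ll\log x$. For the inductive step, split $S_{j+1}$ at $P=\exp(C'/\epsilon_{j+1})$, with $C'$ large in terms of $j$. The primes up to $P$ contribute $O_j(v)$ by Mertens' theorem. The others contribute at most
\[
P^{-\epsilon_j/2}\sum_{p\in\cR_{j+1}}(p-1)^{\epsilon_j-1}\le\exp\bigl(-C'v/2+O(S_j)\bigr)\le1.
\]
This proves the claim. The number of $m$ is then at most $(x\log x)^{1-\epsilon_k}\exp(O(S_k))$.
\end{proof}

We have not proved Pomerance's conjecture or \eqref{conj}. For $k=1$, the exponent in Theorem \ref{main} exceeds the conjectured one by a factor of order $(\log_3x)^3$. There are two sources of loss. The first is \eqref{room}, where the translations must be numerous enough to randomize $2\nu$ large primes at once. This is what limits $w$ in \eqref{range}. The second is that a saving of $e^{-w}$ is obtained with multipliers of density about $w^{-w}$. To reach the conjectures by this route, both losses would have to be removed.

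\end{document}
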